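\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\let\phi=\varphi
\let\theta=\vartheta
\let\vn=\varnothing
\newcommand{\lra}{\longrightarrow}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\LL}{\mathbb L}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}

\begin{document}

\title{A Ramsey class for lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite lattices equipped with linear extensions form a Ramsey class, the subobjects being sublattices. For colourings of single elements this is a theorem of Ne\v{s}et\v{r}il and R\"odl from 1984. The proof iterates a variant of the partite construction whose amalgamations are not free: they insert comparabilities which keep the joins and meets of the amalgamated lattices intact.

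We then determine the Ramsey degree of every finite lattice and the universal minimal flow of the automorphism group of the generic locally finite lattice. Finally we obtain a canonical Ramsey theorem for lattices, in which the number of colours is arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Structural Ramsey theory}

Ramsey's theorem~\cite{Ramsey} deals with finite sets carrying no structure. One of the main aims of structural Ramsey theory is to find out for which kinds of finite structures it remains true.

\begin{dfn}
Consider a class of finite structures with a specified notion of subobject. For members $F$, $G$, $H$ of the class and a positive integer $c$ we write
\[
	H\lra (G)^F_c
\]
if, whenever the subobjects of $H$ isomorphic to $F$ are coloured with $c$ colours, some subobject of $H$ isomorphic to $G$ has all its copies of $F$ in one colour. The class has the \emph{$F$-Ramsey property} if such an $H$ exists for all $G$ and $c$. It is a \emph{Ramsey class} if this holds for each of its members~$F$.
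\end{dfn}

The basic example is the class of ordered hypergraphs~\cite{AH,NR77}; the survey~\cite{HK} describes many others. Two of them will be used in this article. An \emph{ordered poset} is a finite partially ordered set $(P,\le)$ together with a \emph{linear extension}, that is, a linear order $\prec$ such that $u<v$ implies $u\prec v$. Its subobjects are arbitrary subsets with the two induced orders. The following result goes back to~\cite{NR84} and~\cite{PTW}; see~\cite{NR18} for a proof by the partite method.

\begin{thm}\label{thm:posets}
Ordered posets form a Ramsey class.
\end{thm}

The second example concerns structures in which only \emph{closed} subsets count as subobjects. Recall that a Steiner $(r,t)$-system is an $r$-uniform hypergraph in which no $t$ vertices lie in two edges. Bhat, Ne\v{s}et\v{r}il, Reiher, and R\"odl~\cite{BNRR} showed that ordered Steiner $(r,t)$-systems form a Ramsey class if the subobjects are the \emph{strongly induced} subsystems, which contain every edge meeting them in at least $t$ vertices. They also showed that for $t<r$ ordinary induced subsystems will not do. Thus the partial operation sending $t$ vertices to the edge through them has to be regarded as part of the structure.

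Partial operations were treated in general by Hubi\v{c}ka and Ne\v{s}et\v{r}il~\cite{HN} and by Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il~\cite{EHN}. We state the special case of~\cite[Theorem~1.3]{EHN} that we need. Fix finitely many unary predicates and finitely many partial binary operations. An embedding between linearly ordered structures of this type is an increasing map $\alpha$ which preserves the predicates and their negations and satisfies $\alpha(x\circ y)=\alpha(x)\circ\alpha(y)$ for every operation $\circ$, where either side is defined if and only if the other one is. Subobjects are images of embeddings.

\begin{thm}\label{thm:functions}
The finite linearly ordered structures of any such type form a Ramsey class.
\end{thm}

\subsection{Lattices}

Theorem~\ref{thm:posets} has an order but no operations, and Theorem~\ref{thm:functions} has operations which are not required to satisfy any laws. In a lattice there are two operations, and each of them determines the order. Lattices are finite unless we say otherwise, and a sublattice is a subset closed under $\vee$ and $\wedge$.

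Strong inducedness is an instance of this notion. With a Steiner $(r,t)$-system one can associate the lattice consisting of the sets of fewer than $t$ vertices, the edges, and an additional top element. An induced subsystem gives rise to a sublattice precisely if it is strongly induced. It is therefore natural to ask whether the theorem of~\cite{BNRR} has a counterpart for all lattices.

The Ramsey theory of lattices is, in fact, much older; see the survey of Pr\"omel and Voigt~\cite{PV}. Boolean lattices are covered by the theorem of Graham and Rothschild~\cite{GR}. Ne\v{s}et\v{r}il and R\"odl~\cite{NR84} proved that the class of all lattices has the $F$-Ramsey property when $F$ has a single element. We know of no other lattice $F$ for which this property has been established, not even the chain with two elements. When only one of the two operations has to be preserved, there is a complete answer: Soki\'c~\cite{Sokic} proved that semilattices with linear extensions form a Ramsey class. With both operations the known results point in the opposite direction. Kechris and Soki\'c~\cite{KS} showed that no choice of linear orders turns the distributive lattices into a hereditary Ramsey class, and Ma\v{s}ulovi\'c~\cite{Mas} extended this to many other varieties of lattices.

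\begin{dfn}
An \emph{ordered lattice} is a lattice together with a linear extension $\prec$ of its order. An \emph{embedding} of ordered lattices is an injective map preserving $\vee$, $\wedge$, and $\prec$. We write $\Emb(F,G)$ for the set of embeddings of $F$ into $G$. The subobjects of an ordered lattice are its sublattices with the induced linear order.
\end{dfn}

An embedding is determined by its image, so colouring copies is the same as colouring embeddings. Here is our main result.

\begin{thm}\label{thm:main}
Ordered lattices form a Ramsey class.
\end{thm}

This allows us to describe exactly what happens without the linear orders. For a lattice~$F$ let $t(F)$ be the number of its linear extensions divided by $|\Aut(F)|$. Equivalently, $t(F)$ is the number of pairwise non-isomorphic ordered lattices with underlying lattice~$F$.

\begin{thm}\label{thm:degrees}
Let $F$ be a lattice.
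\begin{enumerate}
\item[(i)] For every lattice $G$ and every $c$ there is a lattice $H$ such that every $c$-colouring of the sublattices of $H$ isomorphic to $F$ uses at most $t(F)$ colours inside some sublattice isomorphic to $G$.
\item[(ii)] The number $t(F)$ in \textup{(i)} cannot be decreased.
\item[(iii)] The class of all lattices has the $F$-Ramsey property if and only if $F$ is a linear sum of antichains.
\end{enumerate}
\end{thm}

For instance, chains and lattices of length two satisfy the condition in (iii), whereas the pentagon has $t(F)=3$. Pudl\'ak and T\r{u}ma~\cite{PT} proved that every lattice embeds into the lattice $\Pi_n$ of all partitions of an $n$-set for some~$n$. Since $\Pi_n$ embeds into $\Pi_{n+1}$, we get a concrete Ramsey theorem for partitions.

\begin{cor}
In Theorem~\ref{thm:degrees}\,\textup{(i)} one can take $H=\Pi_n$ for every sufficiently large~$n$. \qed
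\end{cor}

There is a countable, locally finite, homogeneous lattice $\LL$ containing all finite lattices, and it is unique up to isomorphism (see~\cite{Jonsson,AT}). The correspondence of Kechris, Pestov, and Todorcevic~\cite{KPT} translates our results as follows.

\begin{cor}\label{cor:flow}
The ordered lattices have a Fra\"iss\'e limit $(\LL,\prec)$, whose automorphism group is extremely amenable. The universal minimal flow of $\Aut(\LL)$ is the space of all linear extensions of $\LL$. In particular, it is metrisable.
\end{cor}

Ne\v{s}et\v{r}il and R\"odl~\cite{NR84} also considered partitions of lattices into an unbounded number of classes. Our last result treats such partitions for copies of an arbitrary $F$, in the manner of the canonical theorem of Erd\H{o}s and Rado~\cite{ER}.

\begin{thm}\label{thm:canonical}
For all ordered lattices $F$ and $G$ there is an ordered lattice $H$ with the following property. For every equivalence relation $\sim$ on $\Emb(F,H)$ there are $g\in\Emb(G,H)$ and a possibly empty sublattice $A$ of $F$ such that all $e,e'\in\Emb(F,G)$ satisfy
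\begin{equation}\label{eq:canonical}
	g\circ e\sim g\circ e'\quad\Longleftrightarrow\quad e|_A=e'|_A\,.
\end{equation}
\end{thm}

\begin{rem}
Our Ramsey lattices are in general much taller than $G$. So Theorem~\ref{thm:main} does not imply the theorem of~\cite{BNRR}, and it says nothing about rank-preserving embeddings of geometric lattices.
\end{rem}

\section{Why are ordered lattices Ramsey?}

\subsection{Overview}

Every poset can be completed to a lattice without destroying the suprema and infima that exist in it. It therefore suffices to find a poset $P$ with a Ramsey family of copies of $G$ such that the joins and meets of each copy are suprema and infima in $P$. Theorems~\ref{thm:posets} and~\ref{thm:functions} supply a first approximation. Its defect is that two elements $a$, $b$ of a copy can have an upper bound $x$, somewhere else in $P$, which is not above their join.

One would like to repair this by adding the missing comparabilities, but their consequences are hard to control. Suppose, for example, that for $0\le i<N$ we have prescribed
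\[
	p_i=u_i\vee r_i\,,\qquad v_{i+1}=w_i\wedge t_i\,,\qquad v_i,r_i\le w_i\,,\qquad u_{i+1}\le p_i,t_i\,.
\]
Then $u_i\le v_i$ implies $p_i\le w_i$ and hence $u_{i+1}\le v_{i+1}$. So $u_0\le v_0$ forces $u_N\le v_N$, although the given poset has no chain with more than three elements. Such long derivations stand in the way of the criterion of~\cite{HN}, which requires obstacles to completion of bounded size.

We avoid these derivations as follows. Each defect has a \emph{span}, which measures how far $x$ lies above $a$ and $b$. Given a system without defects of span at most $k$, we run the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR81} over it and obtain a system without defects of span at most $k+1$. The heights do not change, so after boundedly many rounds no defect is left.

Repeating the partite construction in order to improve a Ramsey object is a familiar idea. It is done twice in~\cite{BNRR} and many times in~\cite{HN} and in the girth Ramsey theorem of Reiher and R\"odl~\cite{RR}. What is new here is the amalgamation step in Subsection~\ref{subsec:amalgam}. Instead of keeping the copies of the previous picture as free as possible, we put an explicit order on their union. This order is large enough to repair the defects which the amalgamation would create, and small enough to project to the order of the given system.

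For the rest of this section we fix ordered lattices $F$, $G$ and a number of colours $c$. We put $E=\Emb(F,G)$ and assume $E\ne\vn$, as otherwise $H=G$ satisfies $H\lra(G)^F_c$.

\subsection{The Hales--Jewett theorem}

Let $Q$ be a finite nonempty set and let $*\notin Q$. A \emph{line} is a word $\ell\in(Q\cup\{*\})^n$ in which $*$ occurs at least once. For $q\in Q$ we denote by $\ell(q)\in Q^n$ the word obtained by replacing every $*$ by $q$.

\begin{thm}[Hales and Jewett~\cite{HJ}]\label{thm:HJ}
Given $Q$ and $c$ there is a positive integer $n$ such that for every $c$-colouring of $Q^n$ there is a line $\ell$ for which $\{\ell(q)\colon q\in Q\}$ is monochromatic.
\end{thm}

\subsection{Systems}

A map $g$ between posets is an \emph{order embedding} if $g(a)\le g(b)$ is equivalent to $a\le b$.

\begin{dfn}
A \emph{system} is a finite poset $P$ together with a set $\cG(P)$ of order embeddings $G\to P$. We put
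\[
	\cF(P)=\{g\circ e\colon g\in\cG(P),\ e\in E\}\,.
\]
The triples $\bigl(g(a),g(b),g(a\vee b)\bigr)$ with $g\in\cG(P)$ and $a,b\in G$ are the \emph{join triples} of $P$. \emph{Meet triples} are defined dually. The system is
\begin{itemize}
\item \emph{Ramsey} if for every $c$-colouring of $\cF(P)$ there is some $g\in\cG(P)$ such that $\{g\circ e\colon e\in E\}$ is monochromatic;
\item \emph{coherent} if every join triple is determined by its first two entries, and so is every meet triple;
\item \emph{exact} if $s$ is the supremum of $a$ and $b$ in $P$ for every join triple $(a,b,s)$, and their infimum for every meet triple $(a,b,s)$.
\end{itemize}
\end{dfn}

Since the members of $E$ preserve joins, $\bigl(q(f),q(f'),q(f\vee f')\bigr)$ is a join triple for all $q\in\cF(P)$ and $f,f'\in F$. The same goes for meets.

\begin{dfn}
A \emph{height function} on a system $P$ is a map $\hgt\colon P\to[h]=\{1,\dots,h\}$ such that $\hgt(u)<\hgt(v)$ whenever $u<v$, and $\hgt(g(a))<\hgt(g(b))$ whenever $g\in\cG(P)$ and $a\prec b$. If $a,b\le x$ or $x\le a,b$, then the \emph{span} of $(a,b;x)$ is
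\[
	|2\hgt(x)-\hgt(a)-\hgt(b)|\,.
\]
The system is \emph{$k$-exact} if the following two statements hold.
\begin{itemize}
\item If $(a,b,s)$ is a join triple, $a,b\le x$, and $(a,b;x)$ has span at most $k$, then $s\le x$.
\item If $(a,b,s)$ is a meet triple, $x\le a,b$, and $(a,b;x)$ has span at most $k$, then $x\le s$.
\end{itemize}
\end{dfn}

Span zero means $a=b=x$, and then $s=x$ as well. So every system with a height function is $0$-exact. On the other hand, no span exceeds $2h$, so $2h$-exact systems are exact.

\begin{dfn}
A \emph{picture} over a system $B$ is a system $P$ together with a \emph{projection} $\pi\colon P\to B$ such that $u<v$ implies $\pi(u)<\pi(v)$, and $\pi\circ g\in\cG(B)$ for all $g\in\cG(P)$.
\end{dfn}

A projection maps join triples to join triples and meet triples to meet triples. If $B$ has a height function, we always equip $P$ with the height function $\hgt(u)=\hgt(\pi(u))$.

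\subsection{The preliminary Ramsey system}

\begin{prop}\label{prop:start}
There is a coherent Ramsey system which has a height function.
\end{prop}

\begin{proof}
Regard $F$ and $G$ as ordered posets and let $B$ be an ordered poset with $B\lra(G)^F_c$, as provided by Theorem~\ref{thm:posets}. Let $\cG(B)$ consist of all embeddings of ordered posets $G\to B$. Then $B$ is a Ramsey system, because a colouring of $\cF(B)$ can be extended arbitrarily to all copies of the ordered poset $F$. The position of an element in the linear order of $B$ is a height function. It remains to find a coherent Ramsey picture over $B$.

We apply Theorem~\ref{thm:functions} with two partial operations $\vee$, $\wedge$ and one predicate $U_b$ for each $b\in B$. For $g\in\cG(B)$ let $G_g$ be the structure on $G$ with its two operations and its linear order, in which each $a\in G$ satisfies $U_{g(a)}$ and no other predicate. Define $F_\phi$ for $\phi\in\cF(B)$ in the same way. Every $e\in E$ is an embedding of $F_{g\circ e}$ into $G_g$.

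Let $D_0$ be the disjoint union of the structures $G_g$, placed one after the other, with the operations undefined between different summands. Enumerate $\cF(B)=\{\phi_1,\dots,\phi_N\}$ and choose structures $D_1,\dots,D_N$ with
\[
	D_j\lra(D_{j-1})^{F_{\phi_j}}_c\qquad\text{for all } j\in[N]\,.
\]
Let $\cG(P)$ be the set of all embeddings $G_g\to D_N$ with $g\in\cG(B)$, and let $P$ be the union of their images. Every $u\in P$ satisfies exactly one predicate, which we call $U_{\pi(u)}$. We order $P$ by declaring $u<v$ if $\pi(u)<\pi(v)$. An embedding $\theta\colon G_g\to D_N$ satisfies $\pi\circ\theta=g$, and so it is an order embedding into $P$. Thus $P$ is a picture over $B$. It is coherent, since the last entry of a join or meet triple is the value of an operation of $D_N$ at the first two entries.

Now let a $c$-colouring of $\cF(P)$ be given. Each $q\in\cF(P)$ is an embedding of $F_{\pi\circ q}$ into $D_N$, and we colour the remaining embeddings of the structures $F_\phi$ arbitrarily. Using the partition relations for $j=N,\dots,1$ in turn, we find an embedding $\iota\colon D_0\to D_N$ and a map $\chi\colon\cF(B)\to[c]$ such that every copy of $F_\phi$ in $\iota(D_0)$ has colour $\chi(\phi)$. As $B$ is Ramsey, there is some $g\in\cG(B)$ such that $\chi$ is constant on $\{g\circ e\colon e\in E\}$. The restriction of $\iota$ to $G_g$ is the required member of $\cG(P)$.
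\end{proof}

\subsection{Amalgamation}\label{subsec:amalgam}

The following lemma is the heart of the proof.

\begin{lem}\label{lem:amalgam}
Let $B$ be a coherent $k$-exact system, let $(P,\pi)$ be a coherent $(k+1)$-exact picture over $B$, and let $\phi\in\cF(B)$. Put
\[
	Q=\{q\in\cF(P)\colon \pi\circ q=\phi\}\,.
\]
Then there are a coherent $(k+1)$-exact picture $(P',\pi')$ over $B$ and a family of maps $\iota_\ell\colon P\to P'$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\ell$ we have $\pi'\circ\iota_\ell=\pi$, and $\iota_\ell\circ g\in\cG(P')$ for all $g\in\cG(P)$.
\item[(ii)] For every $c$-colouring of $\cF(P')$ there is some $\ell$ such that $\{\iota_\ell\circ q\colon q\in Q\}$ is monochromatic.
\end{enumerate}
\end{lem}

\begin{proof}
If $Q=\vn$ we take $P'=P$ and the identity map. Otherwise let $n$ be given by Theorem~\ref{thm:HJ}, and let $\Lambda$ be the set of lines in $(Q\cup\{*\})^n$. For $\lambda\in Q\cup\{*\}$, $u\in P$, and $f\in F$ we define an element of $P$ by
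\[
	\lambda[u,f]=\begin{cases} u&\text{if }\lambda=*,\\ \lambda(f)&\text{if }\lambda\in Q.\end{cases}
\]
Three properties of this notation are immediate.
\begin{enumerate}
\item[(A)] If $u\le u'$ and $f\le f'$, then $\lambda[u,f]\le\lambda[u',f']$.
\item[(B)] The projection of $\lambda[u,f]$ is $\pi(u)$ or $\phi(f)$.
\item[(C)] If $(a,b,s)$ is a join triple of $P$ and $f_a,f_b\in F$, then
\[
	\bigl(\lambda[a,f_a],\,\lambda[b,f_b],\,\lambda[s,f_a\vee f_b]\bigr)
\]
is a join triple of $P$. The same holds for meets.
\end{enumerate}

Let $(\ell,u),(m,v)\in\Lambda\times P$. A \emph{witness} from $(\ell,u)$ to $(m,v)$ is a pair $(f,f')\in F^2$ such that
\begin{equation}\label{eq:w1}
	\pi(u)\le\phi(f)\le\phi(f')\le\pi(v)
\end{equation}
and
\begin{equation}\label{eq:w2}
	\ell_i[u,f]\le m_i[v,f']\qquad\text{for all }i\in[n]\,.
\end{equation}
As $\phi$ is an order embedding, \eqref{eq:w1} implies $f\le f'$. We write $(\ell,u)\tle(m,v)$ if there is such a witness, or if $\ell=m$ and $u\le v$.

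\begin{claim}
The relation $\tle$ is a preorder.
\end{claim}

\begin{proof}
It is reflexive. Suppose $(\ell,u)\tle(m,v)\tle(p,w)$. If both relations hold without witnesses, then $\ell=p$ and $u\le w$. If exactly one of them has a witness, then by (A) the same pair is a witness from $(\ell,u)$ to $(p,w)$. Finally, suppose that they have witnesses $(f_1,f_1')$ and $(f_2,f_2')$. Then $\phi(f_1')\le\pi(v)\le\phi(f_2)$, whence $f_1'\le f_2$ and
\[
	\ell_i[u,f_1]\le m_i[v,f_1']\le m_i[v,f_2]\le p_i[w,f_2']
\]
for all $i\in[n]$. So $(f_1,f_2')$ is a witness from $(\ell,u)$ to $(p,w)$.
\end{proof}

Let $P'$ be the poset obtained from $(\Lambda\times P,\tle)$ by identifying equivalent pairs, and let $\iota_\ell(u)$ be the class of $(\ell,u)$. Applying~\eqref{eq:w2} at a coordinate with $\ell_i=*$, we see that $(\ell,u)\tle(\ell,v)$ implies $u\le v$. Thus every $\iota_\ell$ is an order embedding, and we put
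\[
	\cG(P')=\{\iota_\ell\circ g\colon \ell\in\Lambda,\ g\in\cG(P)\}\,.
\]
Since $(\ell,u)\tle(m,v)$ implies $\pi(u)\le\pi(v)$, the formula $\pi'(\iota_\ell(u))=\pi(u)$ defines a monotone map $\pi'\colon P'\to B$.

\begin{claim}\label{clm:equal}
The map $\pi'$ is a projection. Moreover, for distinct lines $\ell$ and $m$ we have $\iota_\ell(u)=\iota_m(v)$ if and only if there is some $f\in F$ such that
\begin{equation}\label{eq:equal}
	\pi(u)=\pi(v)=\phi(f)\qquad\text{and}\qquad \ell_i[u,f]=m_i[v,f]\ \text{ for all }i\in[n]\,.
\end{equation}
\end{claim}

\begin{proof}
If~\eqref{eq:equal} holds, then $(f,f)$ is a witness in both directions, so $\iota_\ell(u)=\iota_m(v)$. Now suppose that $(\ell,u)\tle(m,v)$ and $\pi(u)=\pi(v)$. If $\ell=m$, then $u\le v$, and hence $u=v$ because $\pi$ is a projection. If $\ell\ne m$, there is a witness $(f,f')$, and~\eqref{eq:w1} gives $f=f'$ and $\pi(u)=\phi(f)$. By (B) both sides of~\eqref{eq:w2} project to $\phi(f)$, so they are equal, and~\eqref{eq:equal} holds. In both cases $\iota_\ell(u)=\iota_m(v)$. So $\pi'$ is strictly monotone, and the claim follows.
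\end{proof}

Thus $P'$ is a picture over $B$ satisfying (i). To prove (ii), write a word $w\in Q^n$ in the form $w=\ell(q)$. Then $\ell_i[q(f),f]=w_i(f)$ for all $i\in[n]$ and $f\in F$. By Claim~\ref{clm:equal} the map $\iota_\ell\circ q\in\cF(P')$ therefore depends only on $w$, and not on the choice of $\ell$ and $q$. So a colouring of $\cF(P')$ induces a colouring of $Q^n$, and Theorem~\ref{thm:HJ} yields (ii).

It remains to verify coherence and $(k+1)$-exactness. The definition of $\tle$ is unchanged if we reverse the orders of $F$, $G$, $B$, and $P$ and exchange the two entries of each witness. For this reason it suffices to consider join triples. Those of $P'$ are the images of those of $P$ under the maps $\iota_\ell$.

\begin{claim}
The picture $P'$ is coherent.
\end{claim}

\begin{proof}
Let $(a,b,s)$ and $(a',b',s')$ be join triples of $P$ with $\iota_\ell(a)=\iota_m(a')$ and $\iota_\ell(b)=\iota_m(b')$. We need to show $\iota_\ell(s)=\iota_m(s')$. For $\ell=m$ this follows from the coherence of $P$. For $\ell\ne m$, Claim~\ref{clm:equal} provides $f_a,f_b\in F$ with
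\[
	\pi(a)=\pi(a')=\phi(f_a)\,,\qquad \pi(b)=\pi(b')=\phi(f_b)\,,
\]
and with $\ell_i[a,f_a]=m_i[a',f_a]$ and $\ell_i[b,f_b]=m_i[b',f_b]$ for all $i$. Put $f=f_a\vee f_b$. The coherence of $B$ gives $\pi(s)=\pi(s')=\phi(f)$. The coherence of $P$ together with (C) gives $\ell_i[s,f]=m_i[s',f]$ for all $i$. Now Claim~\ref{clm:equal} applies again.
\end{proof}

\begin{claim}
The picture $P'$ is $(k+1)$-exact.
\end{claim}

\begin{proof}
Let $(a,b,s)$ be a join triple of $P$ and suppose that
\[
	(\ell,a)\tle(m,v)\,,\qquad(\ell,b)\tle(m,v)\,,\qquad 2\hgt(v)-\hgt(a)-\hgt(b)\le k+1\,.
\]
We have to prove $(\ell,s)\tle(m,v)$. For $\ell=m$ this follows from the $(k+1)$-exactness of $P$. Otherwise the two relations have witnesses $(f_a,f_a')$ and $(f_b,f_b')$. We shall show that
\[
	f=f_a\vee f_b\qquad\text{and}\qquad f'=f_a'\vee f_b'
\]
form a witness from $(\ell,s)$ to $(m,v)$. Clearly $f\le f'$. For $i\in[n]$ put
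\[
	a_i=\ell_i[a,f_a]\,,\qquad b_i=\ell_i[b,f_b]\,,\qquad s_i=\ell_i[s,f]\,,\qquad v_i=m_i[v,f']\,.
\]
By (C), $(a_i,b_i,s_i)$ is a join triple of $P$. By~\eqref{eq:w2} and (A) we have $a_i,b_i\le v_i$. By~\eqref{eq:w1} and~(B) we have $\hgt(a_i)\ge\hgt(a)$ and $\hgt(b_i)\ge\hgt(b)$. Hence the $(k+1)$-exactness of $P$ shows that
\begin{equation}\label{eq:key}
	\text{if }\hgt(v_i)\le\hgt(v),\text{ then }s_i\le v_i\,.
\end{equation}

\smallskip\noindent\emph{Step 1: $\phi(f')\le\pi(v)$.}
The triple $\bigl(\phi(f_a'),\phi(f_b'),\phi(f')\bigr)$ is a join triple of $B$, and
\[
	\pi(a)\le\phi(f_a')\le\pi(v)\,,\qquad \pi(b)\le\phi(f_b')\le\pi(v)\,.
\]
If $\pi(a)\ne\phi(f_a')$ or $\pi(b)\ne\phi(f_b')$, then $\bigl(\phi(f_a'),\phi(f_b');\pi(v)\bigr)$ has span at most $k$, and we are done by the $k$-exactness of $B$. Otherwise~\eqref{eq:w1} gives $f_a=f_a'$ and $f_b=f_b'$, so $f=f'$, and the coherence of $B$ gives $\pi(s)=\phi(f')$. By (B), every $s_i$ then projects to $\phi(f')$. Choose $i$ with $m_i=*$. Then $v_i=v$, so~\eqref{eq:key} yields $s_i\le v$. Applying $\pi$ we get $\phi(f')\le\pi(v)$.

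\smallskip\noindent\emph{Step 2: $s_i\le v_i$ for all $i\in[n]$.}
By Step~1 and (B) we have $\hgt(v_i)\le\hgt(v)$ for every $i$, so this follows from~\eqref{eq:key}.

\smallskip\noindent\emph{Step 3: $\pi(s)\le\phi(f)$.}
The triple $\bigl(\pi(a),\pi(b),\pi(s)\bigr)$ is a join triple of $B$, and by Step~1
\[
	\pi(a),\pi(b)\le\phi(f)\le\phi(f')\le\pi(v)\,.
\]
If $\phi(f)\ne\pi(v)$, then $\bigl(\pi(a),\pi(b);\phi(f)\bigr)$ has span at most $k$, and we are done by the $k$-exactness of $B$. Otherwise $\phi(f)=\phi(f')=\pi(v)$, so by (B) every $v_i$ projects to $\phi(f)$. Choose $i$ with $\ell_i=*$. Then $s_i=s$, so Step~2 yields $s\le v_i$. Applying $\pi$ we get $\pi(s)\le\phi(f)$.

\smallskip
Steps 1 and 3 establish~\eqref{eq:w1}, and Step 2 establishes~\eqref{eq:w2}.
\end{proof}

This completes the proof of Lemma~\ref{lem:amalgam}.
\end{proof}

\subsection{The partite construction}

\begin{prop}\label{prop:round}
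Over every coherent $k$-exact Ramsey system $B$ there is a coherent $(k+1)$-exact Ramsey picture.
\end{prop}

\begin{proof}
Picture zero is the poset $P_0=\cG(B)\times G$, in which $(g,a)\le(g',b)$ means $g=g'$ and $a\le b$. Its projection is $(g,a)\mapsto g(a)$, and $\cG(P_0)$ consists of the maps $\widehat g\colon a\mapsto(g,a)$ with $g\in\cG(B)$. As a disjoint union of lattices, $P_0$ is exact and coherent.

Enumerate $\cF(B)=\{\phi_1,\dots,\phi_N\}$. For $j=1,\dots,N$ obtain $P_j$ by applying Lemma~\ref{lem:amalgam} to $P_{j-1}$ and $\phi_j$. All these pictures are coherent and $(k+1)$-exact. We show that $P_N$ is Ramsey.

Let $\chi_N$ be a $c$-colouring of $\cF(P_N)$. For $j=N,\dots,1$, part (ii) of the lemma gives one of the maps $\iota^j\colon P_{j-1}\to P_j$ such that the colouring $\chi_{j-1}(q)=\chi_j(\iota^j\circ q)$ of $\cF(P_{j-1})$ takes only one value, say $\chi(\phi_j)$, on the maps $q$ projecting to $\phi_j$. Put $\iota=\iota^N\circ\dots\circ\iota^1$. Since the maps $\iota^j$ commute with the projections,
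\[
	\chi_N(\iota\circ\widehat g\circ e)=\chi(g\circ e)\qquad\text{for all }g\in\cG(B)\text{ and }e\in E\,.
\]
As $B$ is Ramsey, there is some $g$ for which the right side does not depend on $e$. The map $\iota\circ\widehat g\in\cG(P_N)$ is then as required.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

We finish with the Dedekind--MacNeille completion, to which we add a linear order. For an element $u$ of a poset we write $\dn u=\{x\colon x\le u\}$.

\begin{lem}\label{lem:completion}
Let $P$ be a finite poset and let $\eta$ be a map from $P$ to the positive integers such that $u\le v$ implies $\eta(u)\le\eta(v)$. Then there are an ordered lattice $H$ and an order embedding $\delta\colon P\to H$ such that $\delta$ preserves all suprema and infima of pairs that exist in $P$, and $\eta(u)<\eta(v)$ implies $\delta(u)\prec\delta(v)$.
\end{lem}

\begin{proof}
Let $H$ consist of $P$ and all intersections of sets of the form $\dn x$. Ordered by inclusion this is a lattice whose meet is intersection, and $\delta(u)=\dn u$ is an order embedding preserving infima. If $s$ is the supremum of $a$ and $b$, then every set $\dn x$ containing $a$ and $b$ contains $\dn s$. Therefore $\dn a\vee\dn b=\dn s$ holds in $H$. Now order the sets $I\in H$ first by the maximum of $\eta$ on $I$, taken to be $0$ for $I=\vn$, then by $|I|$, and break the remaining ties arbitrarily. This is a linear extension of $H$, and the maximum of $\eta$ on $\dn u$ is $\eta(u)$.
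\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:start} yields a coherent Ramsey system with heights in $[h]$ for some $h$. It is $0$-exact. Applying Proposition~\ref{prop:round} $2h$ times we arrive at a $2h$-exact Ramsey system $P$. Pictures inherit their heights, so these still lie in $[h]$, and $P$ is exact.

Apply Lemma~\ref{lem:completion} to $P$ and $\eta=\hgt$. For every $g\in\cG(P)$ the map $\delta\circ g$ preserves joins and meets by exactness, and it preserves $\prec$ by the definition of a height function. So $\delta\circ g\in\Emb(G,H)$. A $c$-colouring of $\Emb(F,H)$ induces a colouring of $\cF(P)$, and hence there is some $g\in\cG(P)$ such that all maps $\delta\circ g\circ e$ with $e\in E$ have the same colour. Their images are precisely the copies of $F$ in $\delta(g(G))$. This proves $H\lra(G)^F_c$.
\end{proof}

\begin{rem}
The theorem remains true if all embeddings are required to preserve the least and the greatest element. Indeed, some interval of $H$ is a Ramsey object in this sense. Every copy of $F$ spans a unique interval, so otherwise bad colourings of all intervals could be combined into a bad colouring of $H$.
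\end{rem}

\section{The unordered class}

\subsection{The positive result}

\begin{proof}[Proof of Theorem~\ref{thm:degrees}\,\textup{(i)}]
Let $F_1,\dots,F_t$ with $t=t(F)$ represent the ordered versions of $F$, and let $H_0$ be any ordered version of $G$. By Theorem~\ref{thm:main} there are ordered lattices with $H_j\lra(H_{j-1})^{F_j}_c$ for all $j\in[t]$. Every sublattice of $H_t$ isomorphic to $F$ is a copy of exactly one $F_j$. Given a colouring of these sublattices, we use the partition relations for $j=t,\dots,1$ and find a copy of $H_0$ in which, for each $j$, all copies of $F_j$ have the same colour.
\end{proof}

\subsection{The negative result}

The \emph{linear sum} of ordered lattices is obtained by placing them on top of each other, with respect to both $\le$ and $\prec$. It is an ordered lattice containing the summands as sublattices. The next lemma is the \emph{ordering property}. We deduce it from the Ramsey property by a standard device going back to Sierpi\'nski.

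\begin{lem}\label{lem:ordering}
For every lattice $F$ there is a lattice $G$ such that every ordered version of $F$ embeds into every ordered version of $G$.
\end{lem}

\begin{proof}
Order the pentagon $\{0,x,y,z,1\}$, where $x<z$ and $y$ is incomparable with both, so that $x\prec y\prec z$. Let $K$ be the linear sum of this pentagon and all ordered versions of $F$. Let $S$ be the Boolean lattice with four elements, which has only one ordered version. Theorem~\ref{thm:main} provides an ordered lattice $(G,\prec)$ with $G\lra(K)^S_2$.

Let $\prec'$ be any linear extension of $G$. Colour a copy of $S$ red if $\prec$ and $\prec'$ agree on its two middle elements, and blue otherwise. Consider a monochromatic copy of $K$. Any two incomparable elements of it are the middle elements of the copy of $S$ which they generate. If the colour were blue, the pentagon would satisfy $z\prec'y\prec'x$, contrary to $x<z$. So the colour is red, and $\prec'$ agrees with $\prec$ on this copy of $K$.
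\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degrees}\,\textup{(ii)} and \textup{(iii)}]
Take $G$ from Lemma~\ref{lem:ordering}. Given any lattice $H$, fix a linear extension and colour each copy of $F$ by the isomorphism type of the ordered lattice it becomes. Then all $t(F)$ colours occur in every copy of $G$. This proves (ii).

For (iii) it remains to determine when $t(F)=1$. If $F$ is a linear sum of antichains, then any two linear extensions differ by an automorphism. Conversely, suppose $t(F)=1$, and let $u,v\in F$ be incomparable. There is a linear extension which lists first the elements strictly below $u$ or $v$, then $u$ and $v$, and then the rest. Exchanging $u$ and $v$ gives another linear extension. The only increasing bijection between these two linear orders is the transposition of $u$ and $v$, which must therefore be an automorphism of $F$. So any two incomparable elements have the same elements strictly above them and the same elements strictly below them. This means that $F$ is a linear sum of antichains.
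\end{proof}

\subsection{The universal minimal flow}

We use two theorems of Kechris, Pestov, and Todorcevic~\cite[Theorems~4.8 and~7.5]{KPT} on a Fra\"iss\'e class of finite linearly ordered structures. First, if the class is Ramsey, then the automorphism group of its limit is \emph{extremely amenable}, i.e., each of its continuous actions on a nonempty compact space has a fixed point. Second, suppose in addition that the class has the ordering property and that admissible orders of substructures can always be extended to admissible orders of the whole structure. Then the unordered structures form a Fra\"iss\'e class, whose limit is the reduct of the ordered limit, and the space of admissible orders of this limit is the universal minimal flow of its automorphism group.

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
The class of ordered lattices is hereditary, and linear sums show that it has the joint embedding property. Being a Ramsey class of rigid structures, it then has the amalgamation property (see~\cite{HK}), so it is a Fra\"iss\'e class. Every linear extension of a subposet can be extended to a linear extension of the whole poset. The corollary now follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:ordering}.
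\end{proof}

\section{Arbitrarily many colours}

In this section the empty set counts as a sublattice. Let $\Gamma=\Aut(\LL,\prec)$, and let $\Gamma_A$ denote the pointwise stabiliser of a finite sublattice $A$ of $\LL$. Extreme amenability will reduce Theorem~\ref{thm:canonical} to $\Gamma$-invariant equivalence relations. These are governed by the following lemma.

\subsection{Stabilisers}

\begin{lem}\label{lem:stab}
For all finite sublattices $A$ and $B$ of $\LL$, the group $\Gamma_{A\cap B}$ is generated by $\Gamma_A\cup\Gamma_B$.
\end{lem}

\begin{proof}
We may assume that $A$ and $B$ are nonempty. Put $C=A\cap B$ and let $\alpha\in\Gamma_C$. Let $K$ and $D$ be the finite ordered sublattices of $\LL$ generated by $A\cup B$ and by $A\cup\alpha(A)$, respectively, and put $N=2|K|+5$.

Take disjoint ordered lattices $Z_j$ indexed by the residues modulo $2N+1$, where $Z_0=D$ and $Z_1,\dots,Z_{2N}$ are copies of $K$. We arrange them in a cycle by means of \emph{links}~$\theta_j$, each of which maps a sublattice of $Z_j$ isomorphically onto a sublattice of $Z_{j+1}$. For $0\le j<2N$ the link $\theta_j$ is the identity of $A$ if $j$ is even and the identity of $B$ if $j$ is odd. The last link is $\theta_{2N}=\alpha|_A$. Every $Z_j$ contains a copy of $C$, and every link is the identity on $C$.

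Let $\tle$ be the least preorder on $\bigcup_j Z_j$ which contains the lattice orders and makes $u$ and $\theta_j(u)$ equivalent whenever the latter is defined. We use an extra symbol $\bot$, which lies below everything, is fixed by all links, and has $\dn\bot=\vn$. We contend that the following holds.
\begin{enumerate}
\item[$(\star)$] For every $x\in Z_j$ there are $x_i\in Z_i\cup\{\bot\}$ with $x_j=x$ such that $\{u\colon u\tle x\}$ meets each $Z_i$ in the set $\dn x_i$ of that lattice.
\end{enumerate}

Put $x_j=x$. For $i=j,\dots,j+N-1$ let $x_{i+1}$ be the image under $\theta_i$ of the largest element of the domain of $\theta_i$ below $x_i$, or $\bot$ if the domain has no element below $x_i$. This is well defined because the domain is closed under joins. Define $x_{j-1},\dots,x_{j-N}$ in the same way using the inverse links, and let $I$ be the union of the sets $\dn x_i$. All $u\in I$ satisfy $u\tle x$. Moreover, each of the $2N$ links we have crossed \emph{respects} $I$, in the sense that $u\in I$ is equivalent to $\theta_i(u)\in I$. In particular, the same elements of $C$ lie below each $x_i$. To prove~$(\star)$ it suffices to show that the remaining link, from $Z_{j+N}$ to $Z_{j-N}$, respects $I$ as well.

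Among $j+1,\dots,j+N$ there are $|K|+2$ consecutive nonzero residues. Along them the elements $x_i$ form a weakly decreasing sequence in $K\cup\{\bot\}$, so two consecutive ones are equal. One of the two lies in $A\cup\{\bot\}$ and the other in $B\cup\{\bot\}$, so their common value lies in $C\cup\{\bot\}$. From there on the sequence is constant, whence $x_{j+N}\in C\cup\{\bot\}$. Similarly $x_{j-N}\in C\cup\{\bot\}$. Thus both are equal to the largest element of $C\cup\{\bot\}$ below $x$. The remaining link fixes this element and therefore respects $I$. This proves~$(\star)$.

Let $W$ be the quotient poset of $\tle$. By $(\star)$ every $Z_j$ is order embedded into $W$ and its joins are suprema in $W$. By duality its meets are infima in $W$. Since linear orders are lattices, the proof of $(\star)$ also applies to the preorder $\tle'$ generated by the linear orders $\prec$ and the links. So $\tle'$ contains $\tle$ and induces on every $Z_j$ its given linear order. Consequently $\eta(u)=|\{v\colon v\tle' u\}|$ defines a monotone function on $W$ which is strictly increasing on every $(Z_j,\prec)$. Now Lemma~\ref{lem:completion} yields an ordered lattice into which all $Z_j$ embed in such a way that linked elements are identified.

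We embed this ordered lattice into $(\LL,\prec)$ so that $Z_0=D$ is mapped identically. By homogeneity, for $j\in[2N]$ the resulting embedding of $Z_j$ is the restriction to $K$ of some $\alpha_j\in\Gamma$. The links show that each of
\[
	\alpha_1\,,\quad \alpha_1^{-1}\alpha_2\,,\quad\dots\,,\quad\alpha_{2N-1}^{-1}\alpha_{2N}\,,\quad\alpha_{2N}^{-1}\alpha
\]
lies in $\Gamma_A\cup\Gamma_B$. Their product is $\alpha$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:canonical}}

Assume that the theorem fails for $F$ and $G$. We regard $F$ as an ordered sublattice of $(\LL,\prec)$. Call an equivalence relation on $\Emb(F,\LL)$ \emph{bad} if there are no $g\in\Emb(G,\LL)$ and $A$ satisfying~\eqref{eq:canonical}. The equivalence relations on $\Emb(F,\LL)$ form a compact space on which $\Gamma$ acts continuously. For fixed $g$ and $A$, condition~\eqref{eq:canonical} involves only finitely many pairs of embeddings, so the bad relations form a closed invariant subset. This subset is nonempty by compactness, since $\LL$ is the union of a chain of finite sublattices and none of them can serve as $H$. By Corollary~\ref{cor:flow} there is a $\Gamma$-invariant bad relation $\sim$.

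Invariance implies that
\[
	U=\{\alpha\in\Gamma\colon \alpha|_F\sim\mathrm{id}_F\}
\]
is a subgroup of $\Gamma$ containing $\Gamma_F$. Let $A$ be a minimal sublattice of $F$ with $\Gamma_A\subseteq U$. For $\alpha\in U$ we also have $\Gamma_{\alpha(A)}=\alpha\Gamma_A\alpha^{-1}\subseteq U$, so Lemma~\ref{lem:stab} gives $\Gamma_{A\cap\alpha(A)}\subseteq U$. By minimality $\alpha(A)=A$, and as $\alpha$ preserves $\prec$, it fixes $A$ pointwise. Hence $U=\Gamma_A$.

Every member of $\Emb(F,\LL)$ is the restriction of an element of $\Gamma$, and for $\alpha,\beta\in\Gamma$ we have
\[
	\alpha|_F\sim\beta|_F\quad\Longleftrightarrow\quad\alpha^{-1}\beta\in U\quad\Longleftrightarrow\quad\alpha|_A=\beta|_A\,.
\]
So every $g\in\Emb(G,\LL)$ satisfies~\eqref{eq:canonical} with this $A$. This contradicts the fact that $\sim$ is bad, and Theorem~\ref{thm:canonical} is proved. \qed

\begin{thebibliography}{99}

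\bibitem{AT} A. Abogatma and J. K. Truss, \emph{Countable homogeneous lattices}, Order \textbf{32} (2015), 239--243.

\bibitem{AH} F. G. Abramson and L. A. Harrington, \emph{Models without indiscernibles}, J. Symbolic Logic \textbf{43} (1978), 572--600.

\bibitem{BNRR} V. Bhat, J. Ne\v{s}et\v{r}il, Chr. Reiher, and V. R\"odl, \emph{A Ramsey class for Steiner systems}, J. Combin. Theory Ser. A \textbf{154} (2018), 323--349; arXiv:1607.02792.

\bibitem{ER} P. Erd\H{o}s and R. Rado, \emph{A combinatorial theorem}, J. London Math. Soc. \textbf{25} (1950), 249--255.

\bibitem{EHN} D. M. Evans, J. Hubi\v{c}ka, and J. Ne\v{s}et\v{r}il, \emph{Ramsey properties and extending partial automorphisms for classes of finite structures}, Fund. Math. \textbf{253} (2021), 121--153.

\bibitem{GR} R. L. Graham and B. L. Rothschild, \emph{Ramsey's theorem for $n$-parameter sets}, Trans. Amer. Math. Soc. \textbf{159} (1971), 257--292.

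\bibitem{HJ} A. W. Hales and R. I. Jewett, \emph{Regularity and positional games}, Trans. Amer. Math. Soc. \textbf{106} (1963), 222--229.

\bibitem{HK} J. Hubi\v{c}ka and M. Kone\v{c}n\'y, \emph{Twenty years of Ne\v{s}et\v{r}il's classification programme of Ramsey classes}, Computer Science Review; arXiv:2501.17293.

\bibitem{HN} J. Hubi\v{c}ka and J. Ne\v{s}et\v{r}il, \emph{All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms)}, Adv. Math. \textbf{356} (2019), 106791.

\bibitem{Jonsson} B. J\'onsson, \emph{Universal relational systems}, Math. Scand. \textbf{4} (1956), 193--208.

\bibitem{KPT} A. S. Kechris, V. G. Pestov, and S. Todorcevic, \emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. \textbf{15} (2005), 106--189.

\bibitem{KS} A. S. Kechris and M. Soki\'c, \emph{Dynamical properties of the automorphism groups of the random poset and random distributive lattice}, Fund. Math. \textbf{218} (2012), 69--94.

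\bibitem{Mas} D. Ma\v{s}ulovi\'c, \emph{The Ramsey and the ordering property for classes of lattices and semilattices}, Order \textbf{36} (2019).

\bibitem{NR77} J. Ne\v{s}et\v{r}il and V. R\"odl, \emph{Partitions of finite relational and set systems}, J. Combin. Theory Ser. A \textbf{22} (1977), 289--312.

\bibitem{NR81} J. Ne\v{s}et\v{r}il and V. R\"odl, \emph{Simple proof of the existence of restricted Ramsey graphs by means of a partite construction}, Combinatorica \textbf{1} (1981), 199--202.

\bibitem{NR84} J. Ne\v{s}et\v{r}il and V. R\"odl, \emph{Combinatorial partitions of finite posets and lattices---Ramsey lattices}, Algebra Universalis \textbf{19} (1984), 106--119.

\bibitem{NR18} J. Ne\v{s}et\v{r}il and V. R\"odl, \emph{Ramsey partial orders from acyclic graphs}, Order \textbf{35} (2018), 293--300.

\bibitem{PTW} M. Paoli, W. T. Trotter, and J. W. Walker, \emph{Graphs and orders in Ramsey theory and in dimension theory}, Graphs and Order (Banff, 1984), Reidel, Dordrecht, 1985, 351--394.

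\bibitem{PV} H. J. Pr\"omel and B. Voigt, \emph{Recent results in partition (Ramsey) theory for finite lattices}, Discrete Math. \textbf{35} (1981), 185--198.

\bibitem{PT} P. Pudl\'ak and J. T\r{u}ma, \emph{Every finite lattice can be embedded in a finite partition lattice}, Algebra Universalis \textbf{10} (1980), 74--95.

\bibitem{Ramsey} F. P. Ramsey, \emph{On a problem of formal logic}, Proc. London Math. Soc. \textbf{30} (1930), 264--286.

\bibitem{RR} Chr. Reiher and V. R\"odl, \emph{The girth Ramsey theorem}, arXiv:2308.15589.

\bibitem{Sokic} M. Soki\'c, \emph{Semilattices and the Ramsey property}, J. Symbolic Logic \textbf{80} (2015), 1236--1259.

\end{thebibliography}

\end{document}
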